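\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{rema}[theo]{Remark}
\newtheorem{Definition}[theo]{Definition}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Lie}{{\rm Lie}\,}

\title{On the K\"unneth components of the diagonal of abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the K\"unneth components of the diagonal of a complex abelian variety are in general not classes of integral algebraic cycles. On a very general principally polarized abelian variety of dimension $g$, the first component is algebraic if and only if $g\leq 3$, and its algebraic multiples are divisible by all primes $p\leq g/2$. With other polarizations, every prime $p<g$ occurs. In particular, there are abelian threefolds which are not direct factors of products of Jacobians. The obstruction comes from the coherent cohomology of supersingular abelian schemes over $\PP^p$.
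\end{abstract}

\section{Introduction}

Let $X$ be a complex abelian variety of dimension $g$. As $H^*(X,\ZZ)$ has no torsion, the class of the diagonal decomposes as
$$[\Delta_X]=\delta_0+\cdots+\delta_{2g}\quad{\rm in}\ H^{2g}(X\times X,\ZZ),$$
where the integral Hodge class $\delta_i$ acts on $H^*(X,\ZZ)$ as the projector onto $H^i(X,\ZZ)$. We call an integral class {\it algebraic} if it is the class of a cycle with integral coefficients.

Multiplication by $n$ acts on $H^i(X,\ZZ)$ by $n^i$. Hence each $\delta_i$ is a rational combination of classes of graphs, as observed by Lieberman (see \cite{kleiman}, and \cite{DM} for the Chow-theoretic version). The denominators can be taken to involve only primes $p\leq 2g+1$. They cannot be avoided with graphs alone, because $n\equiv n^p$ modulo $p$. We ask whether other cycles can avoid them.

This question is related to the following facts.

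1) If $(X,\theta)$ is principally polarized, the minimal class $\theta^{g-1}/(g-1)!$ is algebraic if and only if the Chern character of the Poincar\'e bundle is, by Beckmann and de Gaay Fortman \cite{BdGF}. Voisin \cite{voisin} relates this condition to $X$ being a direct factor of a product of Jacobians, a property which makes sense without a polarization. Each of these properties implies that $\delta_1$ is algebraic (see Section \ref{secmore}). We know of no converse.

2) Engel, de Gaay Fortman and Schreieder \cite{EGFS} proved that the minimal class is not algebraic on a very general principally polarized abelian variety of dimension $g\geq4$. Engel and Schreieder \cite{ES} then showed that its algebraic multiples are divisible by all primes $p\leq g/2$. Both papers study curves in $X$, by means of degenerations attached to regular matroids.

3) Abelian threefolds satisfy the integral Hodge conjecture \cite{grabowski}, and the principally polarized ones are products of Jacobians. The results of 2) do not apply in this dimension.

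We will show that in general no algebraic correspondence escapes Fermat's congruence.

\begin{Definition}\label{defC}
Let $p$ be a prime and $i\geq1$. We say that $X$ satisfies $(C_{p,i})$ if, whenever a cycle $\Gamma\in{\rm CH}^g(X\times X)$ acts on $H^i(X,\ZZ)$ by an integer $m$ and on $H^{i+p-1}(X,\ZZ)$ by an integer $m'$, one has $m\equiv m'$ modulo $p$. We write $(C_p)$ for $(C_{p,1})$.
\end{Definition}

Under $(C_p)$, the class $m\delta_1$ can be algebraic only if $p$ divides $m$. Our first result concerns explicit varieties.

\begin{theo}\label{theocover}
Let $d$ be a squarefree integer and let $E_1,\ldots,E_g$ be very general complex elliptic curves. Let $\eta_j\in{\rm Pic}^0(E_j)$ have order $d$, and let
$$X\rightarrow E_1\times\cdots\times E_g$$
be the cyclic \'etale cover defined by $\eta_1\boxtimes\cdots\boxtimes\eta_g$. Then $X$ satisfies $(C_p)$ for every prime $p<g$ dividing $d$. The same holds for a very general abelian variety of dimension $g$ with a polarization of type $(1,\ldots,1,d)$.
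\end{theo}

For principal polarizations we prove:

\begin{theo}\label{theoppav}
A very general principally polarized complex abelian variety of dimension $g$ satisfies $(C_p)$ for every prime $p\leq g/2$. Its class $\delta_1$ is algebraic if and only if $g\leq3$.
\end{theo}

Let $\ell$ be the first Chern class of the Poincar\'e bundle on $X\times\widehat X$.

\begin{coro}\label{corointro}
Let $X$ and $p$ be as in Theorem \ref{theocover} or Theorem \ref{theoppav}, and let $m$ be an integer prime to $p$.

(i) The classes $m\delta_1$ and $m\delta_p$ are not algebraic.

(ii) Multiplication by $m$ on $X$ does not factor through a product of Jacobians.

(iii) The curve class $m\,\ell^{2g-1}/(2g-1)!$ on $X\times\widehat X$ is not algebraic.

(iv) In the case of Theorem \ref{theoppav}, the class $m\,\theta^{g-1}/(g-1)!$ is not algebraic.
\end{coro}

Statement (iv) is the known result recalled in 2). Theorem \ref{theoppav} extends it from curves to correspondences, with an independent proof. Theorem \ref{theocover} enlarges the range of primes in (ii) and (iii) from $p\leq g/2$ to $p\leq g-1$. For $g=3$ and $d=2$, it gives an \'etale double cover $X$ of a product of three elliptic curves which is not a direct factor of a product of Jacobians. The integral Hodge conjecture holds on $X$ and $\widehat X$, but fails on $X\times X$ and on $X\times\widehat X$.

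\begin{rema}{\rm We do not determine the exact denominators. We leave open the primes $p\geq g$ for arbitrary polarizations, hence the case of abelian surfaces. For principal polarizations we leave open the primes $g/2<p<g$.}
\end{rema}

The proof goes as follows. A cycle on a very general fiber of a family is defined only after a finite extension of the function field of the base, and we have no control on this extension. We let the cycle act on the complex $R\pi_*\OO$ and restrict to a projective space mapping to the base in characteristic $p$. There, Frobenius allows us to undo the extension. It remains to find abelian schemes over $\PP^p$ for which $R^p\pi_*\OO$ and $R^1\pi_*\OO$ are linked by a nonzero differential of the Leray spectral sequence.

Three ingredients come from earlier work. The action of correspondences on higher direct images of the structure sheaf was developed by Chatzistamatiou and R\"ulling \cite{CR}. The descent step is a case of the derived splinter property studied by Bhatt \cite{bhatt}. The fact that $R\pi_*\OO$ may fail to split in degree $p$ for an abelian scheme is due to Petrov \cite{petrov}. We prove directly the versions we need. Our abelian schemes are higher-dimensional variants of those of Moret-Bailly \cite{MB}; see also \cite{RS}.

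Section \ref{seccorr} establishes the criterion and Section \ref{secss} computes the differential. The two theorems are proved in Section \ref{seclift}. Section \ref{secmore} contains the proof of the corollary and treats other K\"unneth components.

\section{Correspondences and coherent cohomology}\label{seccorr}

We fix a prime $p$ and set $k=\overline{\mathbb{F}}_p$ and $W=W(k)$. A cycle $\Gamma$ on $X\times X$ acts on cohomology by $\Gamma_*a=pr_{2*}(pr_1^*a\smile[\Gamma])$.

\begin{lemm}\label{lespec}
(i) Property $(C_{p,i})$ is invariant under isogenies of degree prime to $p$.

(ii) If one fiber of a projective abelian scheme over an irreducible complex variety satisfies $(C_{p,i})$, then so does a very general fiber.
\end{lemm}

\begin{proof}
(i) Let $\phi:X\rightarrow X'$ and $\psi:X'\rightarrow X$ be isogenies with $\psi\circ\phi=n$ prime to $p$. Suppose that a cycle $\Gamma'$ on $X'\times X'$ acts by $m$ and $m'$ in degrees $i$ and $i+p-1$. Then $\phi^*\circ\Gamma'_*\circ\psi^*$ acts by $n^im$ and $n^{i+p-1}m'$. These are congruent modulo $p$ if and only if $m$ and $m'$ are.

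(ii) The relative Hilbert scheme has countably many components, all proper over the base. A cycle on the square of a very general fiber therefore specializes to a cycle on the square of any fiber. The two classes correspond by parallel transport, which preserves the property of acting by a given integer in a given degree.
\end{proof}

In the rest of this section, $T$ is an integral scheme, flat and quasi-projective over $W$, and $\pi:\mathcal{X}\rightarrow T$ is a projective abelian scheme of relative dimension $g$. We embed the function field $K$ of $T$ in $\CC$ and set $X=\mathcal{X}_K\otimes_K\CC$. Recall that the sheaves $R^j\pi_*\OO=\bigwedge^jR^1\pi_*\OO$ are locally free and commute with base change.

\begin{prop}\label{propext}
Let $\Gamma\in{\rm CH}^g(X\times X)$. There exist a finite extension $K\subset K'\subset\CC$ and a normal integral scheme $T'$ with function field $K'$, projective and surjective over $T$, with the following property. If $\pi':\mathcal{X}'\rightarrow T'$ is the pulled-back family, the complex $R\pi'_*\OO$ has an endomorphism $\Phi$ in the derived category which induces $\Gamma_*$ on each $H^j(X,\OO_X)$.
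\end{prop}

\begin{proof}
Without changing its cohomology class, we may assume that $\Gamma$ is a combination of geometrically integral subvarieties defined over a finite extension $K'$ of $K$. They define a $K'$-point of a product of relative Hilbert schemes over $T$. Let $T'$ be the normalization in $K'$ of the closure of this point. By linearity it is enough to treat one subvariety $Z$. It is the generic fiber of a flat family
$$q:\mathcal{Z}\rightarrow T',\qquad \mathcal{Z}\subset\mathcal{X}'\times_{T'}\mathcal{X}'.$$

Let $\lambda=\pi'_*\Omega^g_{\mathcal{X}'/T'}$ and let $\nu:\widetilde Z\rightarrow Z$ be a resolution of singularities. Using the trace of Serre duality, define
$$t:H^g(Z,\OO_Z)\otimes\lambda_{K'}\rightarrow K',\qquad t(a\otimes\sigma)={\rm tr}_{\widetilde Z}(\nu^*a\smile\nu^*pr_2^*\sigma).$$
We claim that $t$ extends to a morphism $R^gq_*\OO_{\mathcal{Z}}\otimes\lambda\rightarrow\OO_{T'}$.

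As $T'$ is normal, it suffices to check this over the local ring $R$ of a point of codimension $1$. Let $\mathcal{Y}$ be the normalization of $\mathcal{Z}_R$. It is flat and projective over the discrete valuation ring $R$. Let $\omega$ be the cohomology sheaf in degree $-g$ of its relative dualizing complex. This sheaf is reflexive, and Grothendieck duality gives
\begin{equation}\label{eqdual}
H^0(\mathcal{Y},\omega)={\rm Hom}_R(H^g(\mathcal{Y},\OO_{\mathcal{Y}}),R).
\end{equation}
The regular locus of $\mathcal{Y}$ is a local complete intersection over $R$. It therefore carries a canonical morphism $\Omega^g_{\mathcal{Y}/R}\rightarrow\omega$, which is the identity on the smooth locus \cite[Corollary 6.4.13]{liu}. The complement of the regular locus has codimension $\geq2$. Hence, for $\sigma\in\lambda_R$, the form $pr_2^*\sigma$ defines a global section of $\omega$.

By (\ref{eqdual}) we get an $R$-valued linear form on $H^g(\mathcal{Y},\OO)$, and so on $H^g(\mathcal{Z}_R,\OO)$. Over $K'$ it equals $t(\,\cdot\otimes\sigma)$, by the compatibility of traces with the birational morphism $\widetilde Z\rightarrow\mathcal{Y}_{K'}$. This proves the claim.

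The fibers of $q$ have dimension $g$, so there is a truncation morphism $Rq_*\OO\rightarrow R^gq_*\OO[-g]$. Pulling back by the two projections and multiplying, we obtain a pairing
$$R\pi'_*\OO\otimes^LR\pi'_*\OO\otimes\lambda\rightarrow Rq_*\OO\otimes\lambda\rightarrow R^gq_*\OO\otimes\lambda[-g]\stackrel{t}{\rightarrow}\OO_{T'}[-g].$$
Relative duality identifies $R\mathcal{H}om(R\pi'_*\OO\otimes\lambda,\OO_{T'}[-g])$ with $R\pi'_*\OO$. The pairing thus defines an endomorphism $\Phi$ of $R\pi'_*\OO$. For $a\in H^{0,j}(X)$ and $b\in H^{g,g-j}(X)$, it satisfies
$$\int_X\Phi(a)\smile b=\int_{Z}pr_1^*a\smile pr_2^*b.$$
Indeed, the constant comparing the trace with the integral is the same for $X$ and $\widetilde Z$, as both have dimension $g$. Since $Z_*a$ has type $(0,j)$, this gives $\Phi(a)=Z_*a$.
\end{proof}

The next lemma is the case of the derived splinter property \cite{bhatt} that we use. We denote by $F$ the absolute Frobenius.

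\begin{lemm}\label{lesplit}
Let $B=\PP^r_k$ and let $f:B'\rightarrow B$ be proper, surjective and generically finite, with $B'$ integral. Then $\OO_B\rightarrow Rf_*\OO_{B'}$ has a left inverse in the derived category.
\end{lemm}

\begin{proof}
Let $M=R\mathcal{H}om(Rf_*\OO_{B'},\OO_B)$, a bounded complex with coherent cohomology. For $n$ large, Serre vanishing gives
$${\rm Hom}(Rf_*\OO_{B'},\OO(n))=H^0(B,\mathcal{H}^0(M)(n)),$$
and these sections generate $\mathcal{H}^0(M)(n)$. The generic stalk of $\mathcal{H}^0(M)$ is ${\rm Hom}_{k(B)}(k(B'),k(B))$. So there is a morphism $\phi:Rf_*\OO_{B'}\rightarrow\OO(n)$ whose restriction to $\OO_B$ is a nonzero form $c$ of degree $n$.

Choose $e$ with $p^e>n$, and a monomial $x^\mu$ occurring in $c$. Define $\psi:F^e_*\OO(n)\rightarrow\OO_B$ by sending $a^{p^e}x^{\mu+p^e\nu}$ to $ax^\nu$ for $a\in k$, and all other monomials to $0$. Then $\psi(c)$ is a nonzero constant. Up to this constant, the composite
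$$Rf_*\OO_{B'}\rightarrow Rf_*F^e_*\OO_{B'}=F^e_*Rf_*\OO_{B'}\xrightarrow{F^e_*\phi}F^e_*\OO(n)\stackrel{\psi}{\rightarrow}\OO_B$$
is a left inverse.
\end{proof}

Let $\pi:A\rightarrow B$ be an abelian scheme over a $k$-variety, and let $L$ be a line bundle on $B$. Consider the Leray spectral sequence
\begin{equation}\label{eqleray}
E_2^{a,b}=H^a(B,R^b\pi_*\OO_A\otimes L)\Rightarrow H^{a+b}(A,\pi^*L).
\end{equation}
Multiplication by $n$ on $A$ acts on the row $b$ by $n^b$. Taking for $n$ a primitive root modulo $p$, we see that $d_r=0$ for $2\leq r<p$. Thus $E_p=E_2$, and there are differentials
\begin{equation}\label{eqdp}
d_p:H^0(B,R^{i+p-1}\pi_*\OO_A\otimes L)\rightarrow H^p(B,R^i\pi_*\OO_A\otimes L).
\end{equation}

\begin{prop}\label{propcrit}
Let $B=\PP^r_k\rightarrow T$ be a $W$-morphism and let $A=\mathcal{X}\times_TB$. If the differential (\ref{eqdp}) is nonzero for some line bundle $L$, then $X$ satisfies $(C_{p,i})$.
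\end{prop}

\begin{proof}
Let $\Gamma$, $m$, $m'$ be as in Definition \ref{defC}, and let $T'$, $\Phi$ be given by Proposition \ref{propext}. The cohomology sheaves of $R\pi'_*\OO$ are locally free. So $\Phi$ acts on them by $m$ in degree $i$ and by $m'$ in degree $i+p-1$, on the whole of $T'$ and after any base change.

Let $B'\subset B\times_TT'$ be the closure of a closed point of the generic fiber over $B$, and let $f:B'\rightarrow B$ be the projection. Set $C=R\pi_*\OO_A$. Then $\Phi$ induces an endomorphism of $Lf^*C$. Let $\Psi$ be the composite
$$C\rightarrow Rf_*Lf^*C\stackrel{\Phi}{\rightarrow}Rf_*Lf^*C=C\otimes^LRf_*\OO_{B'}\rightarrow C,$$
where the last arrow comes from Lemma \ref{lesplit}. At the generic point of $B$, it acts by $m$ on $\mathcal{H}^i(C)$ and by $m'$ on $\mathcal{H}^{i+p-1}(C)$. The same is true everywhere, as these sheaves are locally free.

Finally, $\Psi\otimes L$ acts on the spectral sequence (\ref{eqleray}) and commutes with $d_p$. Therefore $m-m'$ annihilates the nonzero $k$-linear map (\ref{eqdp}), and $p$ divides $m-m'$.
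\end{proof}

\section{Supersingular abelian schemes over projective space}\label{secss}

Let $E$ be a supersingular elliptic curve over $k$, defined over $\mathbb{F}_p$. We identify its Frobenius kernel with $\alpha_p$.

For a vector bundle $S$ on a $k$-variety $B$, let $\alpha(S)$ be the kernel of the relative Frobenius $S\rightarrow F^*S$, where both bundles are viewed as vector groups. Homomorphisms between such group schemes correspond to linear maps of bundles. The Cartier dual of $\alpha(S)$ is $\alpha(S^\vee)$.

The Frobenius kernel of $E^n\times B$ is $\alpha(\OO^n)$. A subbundle $S\subset\OO^n$ thus defines an abelian scheme
$$\pi:A_S=(E^n\times B)/\alpha(S)\rightarrow B.$$
We set $V_S=R^1\pi_*\OO$ and $S^\perp=(\OO^n/S)^\vee$.

\begin{lemm}\label{leV}
(i) There is an exact sequence
\begin{equation}\label{eqV}
0\rightarrow S^\vee\rightarrow V_S\rightarrow F^*S^\perp\rightarrow0.
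\end{equation}
It is contravariantly functorial for coordinate projections $\OO^n\rightarrow\OO^{n'}$ sending $S$ into a subbundle $S'$.

(ii) Assume that $M=\OO^n/S$ is a line bundle. Then the direct image of $\OO$ by the isogeny $A_S\rightarrow A_{\OO^n}\cong E^n\times B$ has a filtration whose graded pieces are the pull-backs of $M^{-j}$, $0\leq j\leq p-1$.
\end{lemm}

\begin{proof}
(i) We have $V_S=\Lie\widehat A_S$, and the dual isogeny $\widehat A_S\rightarrow\widehat E^n\times B$ has kernel $\alpha(S^\vee)$. For an isogeny $G\rightarrow G'$ of smooth commutative group schemes, the complex $\Lie G\rightarrow\Lie G'$ is the Lie complex of the kernel. In the derived category it depends only on this kernel, functorially \cite[2.1]{illusie}. For $\alpha(S^\vee)$ it is also represented by the zero map $S^\vee\rightarrow F^*S^\vee$. We get a functorial exact sequence
$$0\rightarrow S^\vee\rightarrow V_S\rightarrow\Lie\widehat E^n\otimes\OO_B\rightarrow F^*S^\vee\rightarrow0.$$
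For $S=\OO^n$, the last map is an isomorphism, by comparing ranks. By functoriality for $S\subset\OO^n$, the last map in general identifies with the restriction $F^*(\OO^n)^\vee\rightarrow F^*S^\vee$. Its kernel is $F^*S^\perp$.

(ii) The isogeny is a torsor under $\alpha(M)$, whose algebra of functions is $\bigoplus_{j=0}^{p-1}M^{-j}$. Translations preserve the filtration by the degree and act trivially on its graded pieces. Twisting by the torsor gives the result.
\end{proof}

Suppose that $S$ has rank $p$. The inclusion $\bigwedge^pS^\vee\subset\bigwedge^pV_S$ is a section
$$w_S\in H^0(B,R^p\pi_*\OO\otimes\det S).$$
Take $L=\det S$ in (\ref{eqleray}). The image of $d_p(w_S)$ under (\ref{eqV}) is a class
$$e_S\in H^p(B,F^*S^\perp\otimes\det S).$$
If a coordinate projection $u$ sends $S$ into another subbundle $S'$ of rank $p$, then $u^*w_{S'}=\det(u_{|S})\cdot w_S$. The spectral sequence being functorial, we have
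\begin{equation}\label{eqfunc}
u^*e_{S'}=\det(u_{|S})\cdot e_S\quad{\rm in}\ H^p(B,F^*S^\perp\otimes\det S').
\end{equation}

From now on $B=\PP^p_k$, with homogeneous coordinates $x=(x_1,\ldots,x_p)$ and $z$.

\begin{prop}\label{prophyp}
Let $S_1$ be the kernel of $(x,z):\OO^{p+1}\rightarrow\OO(1)$. Then $e_{S_1}\neq0$.
\end{prop}

\begin{proof}
Here $M=\OO(1)$ and $S_1^\perp\cong\det S_1\cong\OO(-1)$. The line bundles $\OO(-1),\ldots,\OO(-p)$ have no cohomology on $\PP^p$. Lemma \ref{leV}(ii) and the K\"unneth formula thus give
$$H^*(A_{S_1},\pi^*\OO(-1))=0.$$
No nonzero differential leaves $E^{p,1}$, since $\dim B=p$. The only differential which can reach it is $d_p$. Hence
$$d_p:H^0(B,{\textstyle\bigwedge^p}V_{S_1}\otimes\OO(-1))\rightarrow H^p(B,V_{S_1}(-1))$$
is surjective. By (\ref{eqV}), its target surjects onto $H^p(B,\OO(-p-1))\cong k$.

It remains to see that the source is spanned by $w_{S_1}$. By (\ref{eqV}) again, the cokernel of $w_{S_1}:\OO\rightarrow\bigwedge^pV_{S_1}\otimes\OO(-1)$ is
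$${\textstyle\bigwedge^{p-1}}S_1^\vee\otimes\OO(-p-1)\cong S_1(-p).$$
This bundle is contained in $\OO(-p)^{p+1}$, so it has no nonzero section.
\end{proof}

To obtain a principal polarization we need a Lagrangian subbundle. Equip $\OO^{2p}=\OO^p\oplus\OO^p$ with the alternating form $\langle(a,b),(a',b')\rangle=a\cdot b'-a'\cdot b$.

\begin{prop}\label{proplag}
There is a Lagrangian subbundle $S_2\subset\OO^{2p}$ on $\PP^p$ with $e_{S_2}\neq0$.
\end{prop}

\begin{proof}
Let $\Sigma$ be the kernel of the surjection
$$\OO^p\oplus\OO(-1)\rightarrow\OO(1),\qquad(a,\beta)\mapsto x\cdot a+z^2\beta.$$
It has rank $p$. The map $\Sigma\rightarrow\OO^{2p}$, $(a,\beta)\mapsto(a,\beta x)$, is injective on each fiber. This is clear where $x\neq0$, and at the point $x=0$ the equation forces $\beta=0$. Its image $S_2$ is thus a subbundle. It is Lagrangian, because
$$a\cdot(\beta'x)-a'\cdot(\beta x)=-z^2\beta\beta'+z^2\beta'\beta=0.$$

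Let $S_3\subset\OO^{2p+1}$ be the subbundle which is the image of $\Sigma$ under
$$\iota:\OO^p\oplus\OO(-1)\rightarrow\OO^{2p+1},\qquad(a,\beta)\mapsto(a,\beta x,\beta z).$$
The projection $u_2$ forgetting the last coordinate maps $S_3$ isomorphically onto $S_2$. The projection $u_1$ forgetting the $p$ middle coordinates maps $S_3$ into $S_1$. If $e_{S_2}=0$, then (\ref{eqfunc}) gives first $e_{S_3}=0$ and then $u_1^*e_{S_1}=0$.

Now the composite
$$S_1^\perp\xrightarrow{u_1^*}S_3^\perp\xrightarrow{\iota^*}\big((\OO^p\oplus\OO(-1))/\Sigma\big)^\vee$$
sends the equation of $S_1$ to the equation of $\Sigma$, so it is an isomorphism. Thus $u_1^*:F^*S_1^\perp\rightarrow F^*S_3^\perp$ is split injective. Hence $u_1^*e_{S_1}\neq0$ by Proposition \ref{prophyp}, and so $e_{S_2}\neq0$.
\end{proof}

\begin{coro}\label{corodiff}
Let $S$ be $S_1$ or $S_2$, and let $A=A_S\times E^c$ with $c\geq0$. For $L=\det S$, the differential (\ref{eqdp}) is nonzero for $1\leq i\leq c+1$.
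\end{coro}

\begin{proof}
We have $d_p(w_S)\neq0$. By the K\"unneth formula, $R\pi_*\OO_A$ contains $R\pi_*\OO_{A_S}[1-i]$ as a direct summand.
\end{proof}

\section{Abelian varieties in characteristic zero}\label{seclift}

We now place the two abelian schemes of Section \ref{secss} in families over $W$. We fix an integer $N\geq3$ prime to $p$.

\begin{proof}[Proof of Theorem \ref{theocover}]
By Lemma \ref{lespec}(i) we may assume $d=p$ in the first statement. The modular curve $Y_1(p)$ is irreducible. So by Lemma \ref{lespec}(ii) it is enough to find one cover of the given form which satisfies $(C_p)$.

Let $Y$ be the moduli scheme over $W$ of elliptic curves with full level $N$ structure, and let $o\in Y(k)$ be a point with fiber $E$. Let $\mathcal{H}\rightarrow Y^g$ be the projective scheme parametrizing finite flat subgroup schemes of order $p$ in the product of the $g$ universal curves. Let $\mathcal{X}\rightarrow\mathcal{H}$ be the dual of the quotient by the universal subgroup. At a complex point, this subgroup is generated by some $(\eta_1,\ldots,\eta_g)$, where we identify $E_j$ with ${\rm Pic}^0(E_j)$. The fiber of $\mathcal{X}$ is then the cover defined by $\eta_1\boxtimes\cdots\boxtimes\eta_g$.

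The tautological inclusion $\OO(-1)\subset\OO^{p+1}\oplus0\subset\OO^g$ on $B=\PP^p_k$ gives a subgroup $\alpha(\OO(-1))\subset E^g\times B$, hence a morphism $h:B\rightarrow\mathcal{H}$. The isogeny $A_{\OO(-1)}\rightarrow A_{\OO^{p+1}}$ has kernel $\alpha(\OO^{p+1}/\OO(-1))$, so its dual has kernel $\alpha(S_1)$. Therefore
$$h^*\mathcal{X}\cong A_{S_1}\times E^{g-p-1}.$$

We claim that $h(B)$ lies in the closure of a point of characteristic $0$ at which all the $\eta_j$ are nonzero. Let $R$ be a complete discrete valuation ring, flat over $W$, with residue field $k(B)$. After a totally ramified extension, we may assume that its uniformizer $\varpi$ satisfies $p\in\varpi^{2p}R$. Choose lifts $t_j\in R$ of $x_j/z$, and set
$$u_j=\varpi t_j\ \ (j\leq p),\qquad u_{p+1}=\varpi,\qquad u_j=\varpi^2\ \ (p+1<j\leq g).$$

Let $W[[\tau]]$ be the completed local ring of $Y$ at $o$. On the formal group of the universal curve, choose a coordinate $s$ such that $[\zeta](s)=\zeta s$ for all $\zeta\in\mu_{p-1}\subset\ZZ_p^*$. One obtains it from any coordinate by forming $\frac1{p-1}\sum_\zeta\zeta^{-1}[\zeta](s)$. Modulo $p$, the series $[p](s)$ is a series in $s^p$, so
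$$[p](s)=p\,s\,f_1(\tau,s)+a(\tau)s^p+s^{2p}f_2(\tau,s).$$
The reduction $\bar a(\tau)$ is the Hasse invariant. It has a simple zero at $\tau=0$ by Igusa's theorem \cite[12.4.3]{KM}.

The series $[p](u_j)/u_j^p$ belongs to $R[[\tau]]$ and reduces to $\bar a(\tau)$ modulo $\varpi$. By Hensel's lemma it has a root $\tau_j\in\varpi R$. We get elliptic curves $\mathcal{E}_j$ over $R$ lifting $E$, with points $P_j\in\mathcal{E}_j(R)$ of order $p$ and of coordinate $u_j$.

The nonzero multiples of $P=(P_1,\ldots,P_g)$ are the points of coordinates $(\zeta u_1,\ldots,\zeta u_g)$ with $\zeta\in\mu_{p-1}$. Hence the flat closure of the group generated by $P$ has equations
$$s_j=(u_j/\varpi)\,s_{p+1}\quad(1\leq j\leq g),\qquad s_{p+1}^p=\varpi^{p-1}s_{p+1}.$$
Its special fiber is a connected subgroup of order $p$, so it is determined by its tangent line. This line is spanned by $(x_1/z,\ldots,x_p/z,1,0,\ldots,0)$. We have thus constructed a morphism ${\rm Spec}\,R\rightarrow\mathcal{H}$ sending the closed point to the generic point of $h(B)$. This proves the claim.

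Let $T\subset\mathcal{H}$ be the reduced closure of the point given by the claim. As $B$ is reduced, $h$ factors through $T$. Proposition \ref{propcrit} and Corollary \ref{corodiff} show that the corresponding complex abelian variety satisfies $(C_p)$. This proves the first statement.

Finally, for squarefree $d$, the product polarization pulls back to an ample line bundle of Euler characteristic $d$ on the cover. Its type is then necessarily $(1,\ldots,1,d)$. The complex moduli space for this type is irreducible, so the second statement follows from Lemma \ref{lespec}(ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{theoppav}]
We first recall that $E^2$ has a polarization with kernel $\alpha_p^2$, as in \cite{MB}. Let $\varphi\in{\rm End}(E)$ be the Frobenius endomorphism. The degree induces the norm from ${\rm End}(E)/\varphi\cong\mathbb{F}_{p^2}$ to $\mathbb{F}_p$. So there is a $\gamma\in{\rm End}(E)$ with $\deg\gamma\equiv-1$ modulo $p$. The Hermitian matrix
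$$\begin{pmatrix}p&\varphi\gamma\\ \overline{\varphi\gamma}&\deg\gamma+1\end{pmatrix}$$
is positive definite of determinant $p$. It defines a polarization whose kernel has order $p^2$. All the entries are inseparable, so this kernel is $\alpha_p^2$.

The commutator pairing identifies $\alpha_p^2$ with its Cartier dual, so it corresponds to a nondegenerate bilinear form on $k^2$. Every subgroup scheme of order $p$ is isotropic \cite[\S23, Lemma 1]{mumford}, so this form is alternating, including for $p=2$. Taking $p$ copies and reordering the factors, we get a polarization of $E^{2p}$ with kernel $\alpha_p^{2p}$. Its bilinear form is a nonzero multiple of the one in Proposition \ref{proplag}.

The subgroup $\alpha(S_2)$ is thus isotropic, of order $p^p$. Hence the polarization descends to a principal polarization on $A_{S_2}$ (see \cite[\S23]{mumford}).

Let $g\geq2p$. The abelian scheme $A_{S_2}\times E^{g-2p}$ is principally polarized, and its $N$-torsion is constant. It therefore defines a morphism from $\PP^p_k$ to the fine moduli scheme $\mathcal{A}_{g,N}$ over $W$, which is smooth and quasi-projective. Let $T$ be the connected component containing the image. Proposition \ref{propcrit} and Corollary \ref{corodiff} provide a principally polarized complex abelian variety satisfying $(C_p)$. By Lemma \ref{lespec}(ii), a very general one satisfies it too.

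Taking $p=2$, we see that $\delta_1$ is not algebraic when $g\geq4$. When $g\leq3$, the variety is a product of Jacobians, and $\delta_1$ is algebraic by Lemma \ref{lejac} below.
\end{proof}

\section{Further consequences}\label{secmore}

The following lemma is standard, and does not depend on the previous sections.

\begin{lemm}\label{lejac}
Let $X$ be a complex abelian variety and let $m$ be an integer. The class $m\delta_1$ is algebraic in each of the following cases.

(a) Multiplication by $m$ factors through a product of Jacobians.

(b) The class $m\,\ell^{2g-1}/(2g-1)!$ is algebraic on $X\times\widehat X$.

(c) The class $m\,\theta^{g-1}/(g-1)!$ is algebraic for a principal polarization $\theta$.
\end{lemm}

\begin{proof}
(a) Write $m=\sum_jb_j\circ a_j$, with $a_j:X\rightarrow J(C_j)$ and $b_j:J(C_j)\rightarrow X$. The normalized Poincar\'e divisor on $C_j\times J(C_j)$ has its class in $H^1\otimes H^1$. With the right sign, it induces the inverse of the restriction $H^1(J(C_j))\rightarrow H^1(C_j)$, and zero in other degrees. The composite
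$$H^*(X)\xrightarrow{b_j^*}H^*(J(C_j))\rightarrow H^*(C_j)\rightarrow H^*(J(C_j))\xrightarrow{a_j^*}H^*(X)$$
is thus algebraic, equal to $(b_j\circ a_j)^*$ in degree $1$, and zero in other degrees. The sum over $j$ is $m\delta_1$.

(b) In dual bases of $H^1(X,\ZZ)$ and $H^1(\widehat X,\ZZ)$, we have $\ell=\pm\sum_je_j\otimes e_j^*$. So $\ell$ induces an isomorphism $H^{2g-1}(\widehat X,\ZZ)\rightarrow H^1(X,\ZZ)$, and zero in other degrees. Up to sign, $\ell^{2g-1}/(2g-1)!$ induces the inverse isomorphism. The composite of these two correspondences is $\pm\delta_1$.

(c) Identify $X$ and $\widehat X$ by $\theta$. In a symplectic basis, one sees that cup product with $\theta^{g-1}/(g-1)!$ maps $H^1$ to $H^{2g-1}$ by the same inverse isomorphism, up to sign. Place a $1$-cycle of class $m\,\theta^{g-1}/(g-1)!$ on the diagonal and compose it with $\ell$. The result has class $\pm m\delta_1$.
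\end{proof}

\begin{proof}[Proof of Corollary \ref{corointro}]
The classes $m\delta_1$ and $m\delta_p$ act on $(H^1,H^p)$ by $(m,0)$ and $(0,m)$. So (i) follows from $(C_p)$. The other statements follow from (i) and Lemma \ref{lejac}.
\end{proof}

We end with the other K\"unneth components.

\begin{theo}\label{theoother}
The varieties of Theorem \ref{theocover} satisfy $(C_{p,i})$ for every prime $p$ dividing $d$ and for $1\leq i\leq g-p$. Those of Theorem \ref{theoppav} satisfy $(C_{p,i})$ for $1\leq i\leq g-2p+1$.

In particular, on a very general abelian variety of dimension $g\geq3$ and of type $(1,\ldots,1,2)$, no odd multiple of $\delta_i$ is algebraic for $i\notin\{0,g,2g\}$.
\end{theo}

\begin{proof}
In Section \ref{seclift} we applied Corollary \ref{corodiff} with $c=g-p-1$ and with $c=g-2p$, using only $i=1$. Lemma \ref{lespec} and Proposition \ref{propcrit} hold for every $i$. The same proofs therefore give $(C_{p,i})$ for $1\leq i\leq c+1$.

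For $p=d=2$, this excludes the odd multiples of $\delta_1,\ldots,\delta_{g-1}$. Transposition exchanges $\delta_i$ and $\delta_{2g-i}$, which excludes the odd multiples of $\delta_{g+1},\ldots,\delta_{2g-1}$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BdGF} T. Beckmann, O. de Gaay Fortman. Integral Fourier transforms and the integral Hodge conjecture for one-cycles on abelian varieties, Compos. Math. 159 (2023).
\bibitem{bhatt} B. Bhatt. Derived splinters in positive characteristic, Compos. Math. 148 (2012).
\bibitem{CR} A. Chatzistamatiou, K. R\"ulling. Higher direct images of the structure sheaf in positive characteristic, Algebra Number Theory 5 (2011).
\bibitem{DM} C. Deninger, J. Murre. Motivic decomposition of abelian schemes and the Fourier transform, J. reine angew. Math. 422 (1991).
\bibitem{EGFS} P. Engel, O. de Gaay Fortman, S. Schreieder. Matroids and the integral Hodge conjecture for abelian varieties, arXiv:2507.15704.
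\bibitem{ES} P. Engel, S. Schreieder. On the degree of subvarieties on abelian varieties, arXiv:2606.31894.
\bibitem{grabowski} C. Grabowski. On the integral Hodge conjecture for 3-folds, Ph.D. thesis, Duke University (2004).
\bibitem{illusie} L. Illusie. D\'eformations de groupes de Barsotti--Tate, Ast\'erisque 127 (1985).
\bibitem{KM} N. Katz, B. Mazur. {\it Arithmetic moduli of elliptic curves}, Ann. of Math. Studies 108, Princeton (1985).
\bibitem{kleiman} S. Kleiman. Algebraic cycles and the Weil conjectures, in {\it Dix expos\'es sur la cohomologie des sch\'emas}, North-Holland (1968).
\bibitem{liu} Q. Liu. {\it Algebraic geometry and arithmetic curves}, Oxford University Press (2002).
\bibitem{MB} L. Moret-Bailly. Familles de courbes et de vari\'et\'es ab\'eliennes sur $\PP^1$, Ast\'erisque 86 (1981).
\bibitem{mumford} D. Mumford. {\it Abelian varieties}, Oxford University Press (1970).
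\bibitem{petrov} A. Petrov. Non-decomposability of the de Rham complex and non-semisimplicity of the Sen operator, arXiv:2302.11389.
\bibitem{RS} D. R\"ossler, S. Schr\"oer. Moret-Bailly families and non-liftable schemes, Algebr. Geom. 9 (2022).
\bibitem{voisin} C. Voisin. Cycle classes on abelian varieties and the geometry of the Abel--Jacobi map, Pure Appl. Math. Q. 20 (2024).
\end{thebibliography}

\end{document}
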